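\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Closed groups of diffeomorphisms]
{Poisson diffeomorphisms and the closed subgroup theorem for diffeomorphism groups}
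\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Poisson diffeomorphisms of any closed Poisson manifold form a regular Fr\'echet--Lie group. This is a special case of the main result: every closed subgroup of the diffeomorphism group of a closed manifold is a regular Lie group, and a closed Lie algebra of vector fields integrates to a regular Lie subgroup if and only if it is invariant under its own flows. No tameness is assumed. The chart comes from a Newton iteration in which long words in the group replace the smoothing operators.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper shows that the symmetries of a geometric structure on a closed manifold form a Lie group. The motivating case is a Poisson structure with arbitrary singularities.

Many stability problems ask whether an orbit of some group of diffeomorphisms is open. The usual strategy is to treat the group as an infinite-dimensional manifold and to apply an inverse function theorem. In Poisson geometry this strategy stops at its first step. Ginzburg \cite{Gi} (see also \cite{GGK}) pointed out that Poisson vector fields are not known to form a tame Fr\'echet space. Miranda, Monnier and Zung \cite{MMZ} worked around this difficulty when they proved the rigidity of Hamiltonian actions of compact semisimple type. Their normal form theorem treats the Poisson diffeomorphisms only as a closed subgroup, and all the smoothing is done on an auxiliary space of functions. This leaves the basic question of whether the Poisson diffeomorphisms form a Lie group at all.

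In finite dimensions such questions are settled by two classical theorems: closed subgroups are Lie groups, and subalgebras integrate to Lie subgroups. Both proofs use the exponential map as a chart. The exponential map of $\Diff(M)$ is not locally surjective \cite{Mi}. Its usual substitute, the Nash--Moser theorem \cite{Ha}, needs smoothing operators, and those of $\Diff(M)$ do not preserve a given subalgebra. Subgroups of $\Diff(M)$ have therefore been treated one class at a time; see \cite{Ne,GN} for the general theory.

We prove both classical theorems for $\Diff(M)$ (Theorems \ref{thm:alg} and \ref{thm:closed}). The only hypothesis on a closed subalgebra is one that is also necessary. The Poisson case is Corollary \ref{cor:poisson}. To our knowledge, all three statements are new. We do not show that the Lie algebras involved are tame, and the proof does not need it.

The proof rests on the fact that composition, unlike the Lie bracket, loses no derivatives. We first use words in the group to build a smooth logarithm whose differential is bounded in every $C^k$-norm. This logarithm is an Euler-like vector field on the group, and its trajectories give the chart. We find them by Newton's method, replacing each correction by velocities of products of curves already constructed.

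Several ingredients are classical. We use partitions of unity as in Whitney's extension theorem, Trotter's product formula, and the formulas of Baker--Campbell--Hausdorff and Magnus. The approximation of a logarithm by iterates appears in \cite{GV}. The use of Euler-like fields to produce charts goes back to Sternberg's linearization theorem and is developed in \cite{BLM}. The bookkeeping of the iteration is of Nash--Moser type, as in \cite{Ha,MMZ}.

{\bf Organization of this paper.} Section 2 recalls the known cases. Section 3 fixes notation and states the results. In Section 4 we construct the logarithm. In Section 5 we prove the main theorems, assuming an existence theorem for the trajectories. That theorem is proved in Appendix 1. Appendix 2 contains the estimates on products of diffeomorphisms used throughout.

\section{The symplectic case and its known extensions}

For a symplectic manifold, Weinstein's neighbourhood theorem \cite{We} identifies the symplectomorphisms near the identity with small closed $1$-forms. Ebin and Marsden \cite{EM} treated symplectic and volume-preserving diffeomorphisms by Hodge theory, and Omori \cite{Om} treated contact diffeomorphisms. Leslie \cite{Le} integrated certain subalgebras under a complementation hypothesis.

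In Poisson geometry, Rybicki \cite{Ry} studied leaf-preserving diffeomorphisms of regular Poisson manifolds. Smilde \cite{Sm} obtained Lie group structures for log-symplectic, elliptic, scattering and cosymplectic manifolds. Each of these arguments uses a linear model or a splitting that is special to the structure.

Two known examples limit what can hold in general.

\begin{example}
On $\R^2/\Z^2$, the vector fields $f\partial_x+g\partial_y$ with $g=0$ for $0\le x\le 1/2$ form a closed subalgebra. It contains $\partial_x$ but is not preserved by the flow of $\partial_x$. So it is not the Lie algebra of a regular Lie subgroup.
\end{example}

\begin{example}
M\u{a}rcu\c{t} \cite{Ma} constructed Poisson structures whose group of Poisson diffeomorphisms is not locally path-connected in the $C^\infty$-topology. So the Lie group topology of a closed subgroup must be allowed to be finer than the induced one, as for the initial Lie subgroups of \cite{Ne}.
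\end{example}

\section{Lie groups of diffeomorphisms}

\subsection{Norms, flows and paths}

Let $M\subset\R^q$ be a closed manifold. We write $\|\cdot\|_k$ for the $C^k$-norm of maps $M\to\R^q$, in particular of vector fields. For a diffeomorphism $g$, $\|g\|_k$ means $\|g-\id\|_k$. We put $|g|=\|g\|_0$ and $\dist(g,h)=\|g-h\|_0=|gh^{-1}|$. For a smooth curve $c:[0,1]\to\Diff(M)$, $\|c\|_k$ is the $C^k$-norm of $c-\id$ on $[0,1]\times M$. By \emph{interpolation} we mean the inequality
\[
\|f\|_j\le C\|f\|_0^{1-j/k}\|f\|_k^{j/k},\qquad j\le k .
\]
The identity is $e$, $\Ad(g)X=g_*X$, and the \emph{velocity} of a curve $g_t$ is $\dot g_t\circ g_t^{-1}$. A map on an open subset of a Fr\'echet space is smooth as soon as it is smooth along smooth curves \cite{KM}. Regularity of Lie groups is meant in Milnor's sense \cite{Mi}.

\begin{defn}
A closed linear space $\fh$ of vector fields on $M$ is \emph{flow invariant} if $\Ad(\exp X)\fh\subset\fh$ for all $X\in\fh$. It is then a subalgebra.
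\end{defn}

Fix such an $\fh$. Let $\cR$ be the Fr\'echet space of uniform limits of step functions $W:[0,1]\to\fh$, with $\|W\|_k=\sup_t\|W(t)\|_k$. Let $\ev(W)$ be the time-one map of $W$. By concatenation and reversal, $G=\ev(\cR)$ is a group. It preserves $\fh$: this is clear for step functions and passes to the limit.

If $g_t$ is the flow of $W$, the curve $s\mapsto\ev(W+sU)$ has at $s=0$ the velocity
\begin{equation}\label{eq:var}
\Ad(g_1)\int_0^1\Ad(g_t^{-1})U(t)\,dt\ \in\fh .
\end{equation}

A \emph{path} is a smooth curve $c:[0,1]\to\Diff(M)$ with $c(0)=e$ and velocity in $\fh$. Pointwise products and inverses of paths are paths, and so are their conjugates by elements of $G$. By \eqref{eq:var}, $s\mapsto\ev(sW)$ is a path.

\subsection{The results}

\begin{thm}\label{thm:alg}
Let $\fh$ be a closed, flow invariant Lie algebra of vector fields on a closed manifold $M$. Then $G$ has a unique structure of connected regular Fr\'echet--Lie group with the following properties.
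\begin{enumerate}
\item The inclusion $G\to\Diff(M)$ is smooth, and its differential at $e$ is an isomorphism onto $\fh$.
\item A smooth map from a Fr\'echet manifold to $\Diff(M)$, with values in $G$ and all velocities in $\fh$, is smooth as a map to $G$.
\end{enumerate}
Conversely, the Lie algebra of a regular Lie group that injects smoothly into $\Diff(M)$ is invariant under its own flows.
\end{thm}

\begin{thm}\label{thm:closed}
Let $H$ be a subgroup of $\Diff(M)$ that is closed in the $C^\infty$-topology. Then $H$ has a unique structure of regular Fr\'echet--Lie group such that a map from a Fr\'echet manifold to $H$ is smooth exactly when it is smooth as a map to $\Diff(M)$. Its Lie algebra is $\{X:\exp(tX)\in H\text{ for all }t\}$.
\end{thm}

\begin{cor}\label{cor:poisson}
The Poisson diffeomorphisms of any closed Poisson manifold $(M,\Pi)$ form a regular Fr\'echet--Lie group. Its Lie algebra is the space of Poisson vector fields, and its smooth curves are the smooth Poisson isotopies.
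\end{cor}

\begin{rem}
Theorem \ref{thm:closed} applies equally to the Poisson diffeomorphisms that commute with a given action or preserve a given momentum map. It also covers the symmetries of Jacobi, Nambu and Dirac structures, of distributions, of closed subsets, and of any family of such objects.
\end{rem}

\section{A logarithm without loss of derivatives}

\subsection{Approximate logarithms}

For $g\in\Diff(M)$, expand $\sum_{j=1}^N(-1)^{j+1}(g-1)^j/j$ in powers of $g$, and read each power as a map $M\to\R^q$. Call the result $\Lambda_N(g)$. For a curve $c$ with $c(0)=e$ and velocity $\xi$, put
\[
J^N(c)=\sum_{j=0}^{N}\frac1{j+1}\int_0^1\big(1-\Ad c(t)\big)^j\xi(t)\,dt .
\]
Both expressions approximate a logarithm. The first involves only compositions. The second lies in $\fh$ when $c$ is a path.

For each $N$, Lemma \ref{lem:formal} gives finitely many words $w_i(x,y)$, $i\ge1$, in the commutator subgroup of the free group, and polynomials $p_i$ with $p_i(0)=0$. For every integer $\ell\ge1$ they satisfy
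\begin{equation}\label{eq:bch}
\Lambda_N(vu)\equiv\Lambda_N(u)+\Lambda_N(v)+\sum_{i\ge1}p_i(1/\ell)\,\Lambda_N\big(w_i(u^\ell,v)\big)
\end{equation}
modulo terms of order $N+1$. Fix an increasing sequence $K_N\ge10^N$ that bounds the lengths of the $w_i$, and also bounds $\ell\sum_i|p_i(1/\ell)|\operatorname{length}(w_i)$ for all $\ell$.

We use the parameters
\[
\eta=\tfrac1{100},\quad \delta_{n+1}=\delta_n^{5/4},\quad \mu_n=\delta_n^{3/2},\quad R_n=\delta_n^{-r},\quad \ell_n=\lceil\delta_n^{-\eta}\rceil .
\]
Let $N_n$ be the largest $N$ with $K_N\le\delta_n^{-\eta/2}$, so that $N_n\to\infty$. Write $L_n=\Lambda_{N_n}$ and $J_n=J^{N_n}$.

The letters $C,C_k$ denote constants independent of $n$. \emph{The letter $a$ denotes exponents that depend only on $M\subset\R^q$.} They may change from line to line, but they depend neither on $r$ nor on the order of the norm considered. Finitely many of them occur in the paper. We fix an integer $r$ with $r\ge5a+10$ for all of them, then a large integer $k_1$, and then a small $\delta_0$. Note that $\prod_{m<n}\delta_m^{-1}\le\delta_n^{-4}$ and $C_k^n\le C_k'\delta_n^{-1}$.

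\subsection{Reference paths}

A path $c$ is \emph{admissible of level $n$} if $\|c\|_0\le\delta_n$ and $\|c\|_{k_1}\le R_n$. By interpolation and the choice of $k_1$ and $\delta_0$, it then satisfies
\begin{equation}\label{eq:adm}
\|c\|_r\le\delta_n^{1-\eta}.
\end{equation}
Let $\cU_n$ be the set of endpoints of these paths.

Choose a $\mu_n$-net $\{x_\alpha\}$ in $M$ with at most $\delta_n^{-a}$ points. Let $\sigma_n(h)\in\R^{d_n}$ be the list of coordinates of the vectors $(h(x_\alpha)-x_\alpha)/\mu_n$. Take a smooth $\theta\ge0$ supported in $[-1,1]$ whose integer translates sum to $1$. For each \emph{cell} $Q\in\Z^{d_n}$ put
\[
\varphi_Q(h)=\prod_i\theta\big(\sigma_n(h)_i-Q_i\big).
\]
These functions sum to $1$. Their $j$-th derivatives with respect to $h$, for the $C^0$-norm, have total size at most $C_j\delta_n^{-aj}$. The cell $Q$ is \emph{active} at $h$ if $|\sigma_n(h)-Q|_\infty\le1$.

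A \emph{candidate} for $Q$ is an admissible path of level $n$ with $|\sigma_n(c(1))-Q|_\infty\le2$. Finitely many cells have candidates, and we discard the others. For each remaining cell we choose a candidate $c_Q$ that minimizes
\begin{equation}\label{eq:lex}
\big(\lfloor\|c\|_1/R_n\rfloor,\dots,\lfloor\|c\|_n/R_n\rfloor\big)
\end{equation}
in the lexicographic order. We choose the constant path whenever it is a candidate. We call $c_Q$ a \emph{reference} of level $n$, and put $u_Q=c_Q(1)$.

Let $h\in\cU_n$, and let $Q$ be active at $h$. Then $Q$ has a candidate. If $|h|\le\mu_n$, then $c_Q$ is constant. Using \eqref{eq:bch} with $N=N_n$, define
\[
h_{Q,0}=hu_Q^{-1},\quad p_{Q,0}=1,\qquad h_{Q,i}=w_i(u_Q^{\ell_n},h_{Q,0}),\quad p_{Q,i}=p_i(1/\ell_n).
\]
When $c_Q$ is constant we keep only $i=0$. These are words of length at most $\delta_n^{-2\eta}$ in $h$ and $u_Q$, and
\begin{equation}\label{eq:child}
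|h_{Q,i}|\le\delta_{n+1}/4,\qquad \sum_{i\ge1}|p_{Q,i}|\operatorname{length}(w_i)\le\delta_n^{\eta/2}.
\end{equation}
Indeed, $|h_{Q,0}|\le C\mu_n$, because $h$ and $u_Q$ are Lipschitz and nearly agree on the net. For $i\ge1$ the exponent sums of $w_i$ vanish, so $|h_{Q,i}|\le C\delta_n^{2-6\eta}$ by Lemma \ref{lem:prod}.

A \emph{branch} of length $n$ is a sequence $\beta=(Q_0,i_0,\dots,Q_{n-1},i_{n-1})$, where $Q_m$ has level $m$. Let $\beta|m$ be its initial part of length $m$. Starting from $g_\emptyset=g$, define
\[
g_{\beta|m+1}=(g_{\beta|m})_{Q_m,i_m},\qquad
\nu_\beta(g)=\prod_{m<n}\varphi_{Q_m}(g_{\beta|m})\,p_{Q_m,i_m}.
\]
The branch is \emph{active} at $g$ if each $Q_m$ is active at $g_{\beta|m}$. Otherwise $\nu_\beta$ vanishes near $g$. A reference of level $n$ is active at $g$ if its cell is active at $g_\beta$ for some active branch $\beta$ of length $n$. By \eqref{eq:child}, $\sum_{|\beta|=n}|\nu_\beta|\le2$.

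\begin{lem}\label{lem:branch}
Let $g\in\cU_0$. Let $\tilde c$ be an admissible path of level $0$ whose endpoint $\tilde g$ satisfies $\dist(g,\tilde g)\le\delta_n^{7/4}$. Suppose that $B_k$ bounds the $C^k$-norms of $\tilde c$ and of the references of level $<n$ active at $g$. Put $D_k=C_k\delta_n^{-a}B_k$.
\begin{enumerate}
\item If $\beta$ has length $n$ and is active at $g$, then $\dist(g_\beta,\tilde g_\beta)\le\delta_n^{-1/4}\dist(g,\tilde g)$. Moreover $\tilde g_\beta$ is the endpoint of an admissible path $\tilde c_\beta$ of level $n$ with $\|\tilde c_\beta\|_k\le D_k$. In particular $g_\beta\in\cU_n$.
\item Let $k\le n$, and suppose that $k=1$ or $D_{k-1}<R_n$. Then every reference of level $n$ active at $g$ satisfies $\|c_Q\|_k\le R_n+D_k$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue along the branch, first for $\tilde g=g$ and then in general. The word of level $m$ multiplies distances by at most $C\delta_m^{-2\eta}$. This gives the distance bound. With \eqref{eq:child} it also gives $|\tilde g_{\beta|m+1}|\le\delta_{m+1}/2$.

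Evaluate that word on the paths $\tilde c_{\beta|m}$ and $c_{Q_m}$. The result is a path to $\tilde g_{\beta|m+1}$ with $C^2$-norm at most $C\delta_m^{0.97}$. Apply Lemma \ref{lem:straight} with $\lceil\delta_m^{-1/2}\rceil$ factors. The new path has $C^0$-norm at most $\delta_{m+1}$. The two operations multiply $C^k$-norms by at most $C_k\delta_m^{-1}$. For $k=k_1$ this shows that the new path is admissible of level $m+1$. For general $k$ it proves (1).

Since $\dist(g_\beta,\tilde g_\beta)\le\mu_n$, the path $\tilde c_\beta$ is a candidate for every cell active at $g_\beta$. Its first $k-1$ entries in \eqref{eq:lex} vanish. So do those of the reference, and comparing the $k$-th entries gives (2).
\end{proof}

We use (2) through the following computation. Let $D^n_k=C_k\delta_n^{-a}B^n_k$, and let $n$ be large in terms of $k$. Since $R_n/R_{n+1}=\delta_{n+1}^{r/5}$, we have
\begin{equation}\label{eq:catch}
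B_k^{n+1}\le R_n+D_k^n\quad\Longrightarrow\quad
\frac{D_k^{n+1}}{R_{n+1}}\le\frac13\Big(1+\frac{D_k^n}{R_n}\Big).
\end{equation}
Suppose that the left side holds whenever $k\le n$ and either $k=1$ or $D^n_{k-1}<R_n$. Then induction on $k$ gives $D_k^n<R_n$ for all large $n$.

Let $\cU^k(B)$ be the set of endpoints of admissible paths of level $0$ with $\|c\|_k\le B$. We say that an estimate holds \emph{uniformly} if, for some $k$ and every $B$, it holds on $\cU^k(B)$ with a constant depending on $B$.

\begin{lem}\label{lem:small}
For every $j$, we have $\|g_\beta\|_j+\|c_Q\|_j\le C\delta_n^{1-\eta}$ uniformly, for the branches of length $n$ and the references of level $n$ active at $g$.
\end{lem}

\begin{proof}
For $i\le k$, let $B^n_i$ be the maximum of $B$ and of the $C^i$-norms of the references of level $<n$ active somewhere on $\cU^k(B)$. It is finite, as there are finitely many references of each level. Apply Lemma \ref{lem:branch} with $\tilde g=g$, and then \eqref{eq:catch}. For large $n$, the $C^k$-norms of $g_\beta$ and $c_Q$ are at most $2R_n$. Their $C^0$-norms are at most $\delta_n$. Now interpolate, with $k$ large compared with $j$.
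\end{proof}

\subsection{The map $V$}

For $g\in\cU_0$ put
\begin{equation}\label{eq:Vn}
V_n(g)=\sum_{|\beta|<n}\nu_\beta(g)\sum_Q\varphi_Q(g_\beta)\,J_{|\beta|}(c_Q)
+\sum_{|\beta|=n}\nu_\beta(g)\,L_n(g_\beta),
\end{equation}
where $Q$ runs over the cells of level $|\beta|$. Then
\begin{equation}\label{eq:tele}
V_{n+1}(g)-V_n(g)=\sum_{|\beta|=n}\sum_Q\nu_\beta(g)\varphi_Q(g_\beta)\,\Delta_Q(g_\beta),
\end{equation}
with
\[
\Delta_Q(h)=J_n(c_Q)+\sum_{i\ge0}p_{Q,i}L_{n+1}(h_{Q,i})-L_n(h).
\]

Let $\cR^\circ$ be a ball $\{\|W\|_{k_1}<\epsilon\}$ so small that the paths $s\mapsto\ev(sW)$ are admissible of level $0$. The \emph{mass} of a sum $\sum b_i\Ad(h_i)$ is $\sum|b_i|$.

For a nondecreasing sequence $B=(B_k)_{k\ge1}$, let $\cK(B)\subset\fh$ be the closed absolutely convex hull of the vectors $\dot c(0)$, where $c$ is a path with $\|c\|_k\le B_k$ for all $k$. We call these paths the \emph{generators} of $\cK(B)$. Elements of $\cK(B)$ have $C^{k-1}$-norm at most $B_k$.

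\begin{prop}\label{prop:V}
The sequence $V_n(g)$ converges in the $C^\infty$-topology to an element $V(g)\in\fh$, and $V(e)=0$. On $\ev(\cR^\circ)$ the following hold.
\begin{enumerate}
\item[(a)] $V\circ\ev$ is smooth on $\cR^\circ$. There are linear operators $dV_g$ on $\fh$ such that $V$ has derivative $dV_gZ$ along any curve $\ev(W_p)$ passing through $g$ with velocity $Z$.
\item[(b)] For every $j$, uniformly, $\|V(g)\|_j\le C$ and
\[
\|dV_gZ-Z\|_j\le C|g|^{\eta/3}\|Z\|_j .
\]
\item[(c)] For every $N$, uniformly in $g$ and for $X\in\fh$ bounded in a suitable $C^k$-norm, with $s=|g|+\|X\|_0$,
\begin{align*}
\|V(g)-X\|_0&\le C\big(\dist(g,\exp X)+s^N\big),\\
\dist(g,\exp X)&\le C\big(\|V(g)-X\|_0+s^N\big).
\end{align*}
\item[(d)] There is an exponent $a_0\ge10$, depending only on $M\subset\R^q$, with the following property. Let $\tilde c,\tilde g,B,D$ be as in Lemma \ref{lem:branch}, with $\dist(g,\tilde g)\le\delta_n^{a_0}$. There is a sum $\tilde\cB=\sum b_i\Ad(h_i)$ of mass at most $C|g|^{\eta/3}$, with $h_i\in G$, $\|h_i\|_2\le\delta_0^{1/2}$ and $\|h_i\|_k\le D_k$, such that for $\|Z\|_1\le1$
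\begin{align*}
V(g)&\in\delta_n^{-a}\cK(D)+O(\delta_n^4),\\
dV_gZ-Z-\tilde\cB Z&\in\delta_n^{-a}\cK(D)+O\big(\delta_n^{0.9}\|Z\|_1+\delta_n^4\big).
\end{align*}
The errors are measured in $\|\cdot\|_0$ and are uniform in $g$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Convergence.} By Lemmas \ref{lem:small} and \ref{lem:defect}, for all $j$ and $N$ the active terms of \eqref{eq:tele} satisfy, uniformly,
\begin{equation}\label{eq:negl}
\|\Delta_Q(g_\beta)\|_j\le C\delta_n^N .
\end{equation}
So $V_n$ converges and is uniformly bounded. The last sum in \eqref{eq:Vn} tends to zero, and the first lies in $\fh$. Hence $V(g)\in\fh$.

\emph{Proof of} (a). If $g$ moves with velocity $Z$, then $g_\beta$ moves with velocity $\partial_\beta Z=\sum\pm\Ad(h)Z$, with one term for each occurrence of $g^{\pm1}$. Here $h=h_{n-1}\cdots h_0$, where $h_m$ is an initial segment of the word of level $m$. There are at most $\delta_n^{-a}$ terms. On active branches, Lemmas \ref{lem:small} and \ref{lem:prod} give $\|h_m\|_j\le C\delta_m^{0.95}$. So the elements $h$ are uniformly bounded in every norm. Their own velocities have the same form.

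Combine this with the bounds on $\varphi_Q$. Along a smooth curve $g=\ev(W_p)$, the $i$-th derivative of \eqref{eq:tele} in $p$ is $O(\delta_n^{-a(i+1)})$ in every norm. By \eqref{eq:negl} and interpolation in $p$, it is $O(\delta_n^N)$ for every $N$. So the series converges with all its derivatives. This proves (a).

\emph{Proof of} (b). Write $\sum_{|\beta|=n}\nu_\beta\partial_\beta=1+\cB_n$. The term $1$ comes from the branches with all $i_m=0$. Let $\cE_nZ$ be the sum of the terms in the derivative of \eqref{eq:Vn} in which a function $\varphi_Q$ is differentiated. The derivative of $L_n$ at $g_\beta$ along a velocity $Y$ is $Y+O(\delta_n^{0.9}\|Y\|_{j+1})$ in $\|\cdot\|_j$. Therefore
\[
dV_gZ=\lim_n\,(1+\cB_n+\cE_n)Z .
\]

By \eqref{eq:child}, $\cB_{n+1}-\cB_n$ has mass at most $C\delta_n^{\eta/2}$. The letter $y$ has exponent sum zero in $w_i$, so the signs in the derivative of $w_i$ cancel. This gives the further bound
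\begin{equation}\label{eq:weak}
\|(\cB_{n+1}-\cB_n)Z\|_0\le C\delta_n^{0.9}\|Z\|_1 .
\end{equation}
Next, $(\cE_{n+1}-\cE_n)Z$ is obtained by differentiating only the scalar coefficients in \eqref{eq:tele}. So \eqref{eq:negl} gives, for all $j$ and $N$,
\begin{equation}\label{eq:E}
\|(\cE_{n+1}-\cE_n)Z\|_j\le C\delta_n^N\|Z\|_0 .
\end{equation}

For $g=e$ all active references are constant, so $V(e)=0$ and $dV_e=1$. Otherwise, let $m$ be the first level at which a nonconstant reference is active at $g$. Then
\[
\cB_m=\cE_m=0,\qquad V_m(g)=L_m(g),\qquad \mu_m<|g|\le\delta_m .
\]
Summing from level $m$ bounds $dV_g-1$ by $C\delta_m^{\eta/2}\le C|g|^{\eta/3}$, which proves (b). The same quantity bounds the mass of every $\cB_n$.

\emph{Proof of} (c). With the same $m$, \eqref{eq:negl} and Lemma \ref{lem:defect} give $V(g)=\Lambda_{N'}(g)+O(|g|^N)$, where $N'=3N+3$. The finitely many small values of $m$ are absorbed in the constant. By Lemma \ref{lem:formal}, Taylor's formula and interpolation,
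\[
\Lambda_{N'}(\exp X)=X+O(\|X\|_0^N),\qquad \dist\big(\exp V(g),g\big)=O(|g|^N).
\]
Both $\Lambda_{N'}$ and $\exp$ are Lipschitz for the $C^0$-norm on $C^1$-bounded sets. This proves (c).

\emph{Proof of} (d). By \eqref{eq:negl}, \eqref{eq:weak} and \eqref{eq:E}, we may replace $V$ by $V_n$ and $dV_g$ by $1+\cB_n+\cE_n$. Let $\tilde\cB$ be $\cB_n$ with $\tilde g$ substituted for $g$ in each word $h$, the coefficients being unchanged. By Lemma \ref{lem:branch}, the new words have the stated bounds. They are $\delta_n^{a_0-1}$-close to the old ones in $C^0$, hence $C\delta_n^4$-close in $C^1$. So $\cB_nZ-\tilde\cB Z=O(\delta_n^4)$.

The vectors $V_n(g)$ and $\cE_nZ$ are linear combinations of the $J_m(c_Q)$ with $m<n$ and of the $L_n(g_\beta)$. The total size of the coefficients is at most $\delta_n^{-a}$. Take $a_0$ to be this exponent plus $10$. By Lemma \ref{lem:branch}, \eqref{eq:adm} and Lemma \ref{lem:defect},
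\[
L_n(g_\beta)=J_n(\tilde c_\beta)+O(\delta_n^{a_0-1}).
\]
Finally, $J_m(c)$ is an integral of vectors $\Ad(c(t)^i)\xi(t)$ with $i\le N_m$, against a measure of mass at most $2^{N_m+1}$. Each such vector is $\pm2$ times the initial velocity of one of the paths
\[
s\mapsto c(t)^i\,c(t\pm s/2)\,c(t)^{-i-1}.
\]
By Lemma \ref{lem:prod} these are generators of $\cK(D)$, after increasing $a$ and $C_k$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Idea of the proof}

In finite dimensions, the curves $g_t=\exp(tX)$ are characterized by the equation $t\,\dot g_tg_t^{-1}=\log g_t$. We replace $\log$ by $V$. A \emph{solution} is a continuous $W\in\cR^\circ$ whose flow $g_t$ satisfies
\begin{equation}\label{eq:ode}
t\,W(t)=V(g_t),\qquad 0\le t\le1 .
\end{equation}
The chart will be the map $W(0)\mapsto g_1$. By Proposition \ref{prop:V}(b), the linearized equation can be solved from either end in every $C^k$-norm. This is the property that the true exponential map lacks.

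\subsection{An existence theorem}

The following result is proved in Appendix 1.

\begin{thm}\label{thm:exist}
For every $k$ and $\epsilon>0$, there are open neighbourhoods of zero $\Omega\subset\fh$ and $\Omega_*\subset\cR$ with the following properties.
\begin{enumerate}
\item[(A)] For each $X\in\Omega$ there is a solution with $W(0)=X$ and $\|W\|_k<\epsilon$.
\item[(B)] For each $W_*\in\Omega_*$ there is a solution with $\ev(W)=\ev(W_*)$ and $\|W\|_k<\epsilon$.
\end{enumerate}
These solutions can be chosen so that bounded sets of data give bounded sets of solutions.
\end{thm}

\subsection{Proof of Theorem \ref{thm:alg}}

\emph{Step 1: the linear equation.} For a continuous $W\in\cR^\circ$ with flow $g_t$, put
\begin{equation}\label{eq:T}
T_t=\Ad(g_t^{-1})\,dV_{g_t}\,\Ad(g_t)-1 .
\end{equation}
By Proposition \ref{prop:V}(b), $\|T_ty\|_j\le Ct^{\eta/3}\|y\|_j$ for every $j$, locally uniformly in $W$. Since $t^{\eta/3-1}$ is integrable, the Picard series solves
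\[
\dot y=t^{-1}T_ty+f
\]
in $\fh$, with either $y(0)$ or $y(1)$ prescribed. The solution is bounded in each norm by the data in the same norm. For $f=0$ and $y(i)=Y$, where $i\in\{0,1\}$, define
\[
\mathcal L^i_W(Y)(t)=\Ad(g_t)(1+T_t)y(t).
\]

We claim that $\mathcal L^i_W(Y)$ is smooth in $(W,Y)$. We have $g_t=\ev(tW(t\,\cdot))$. By \eqref{eq:var} and Proposition \ref{prop:V}(a), $T_ty$ is a smooth function of $tW(t\,\cdot)$ and $y$ that vanishes when its first argument does. Hence $(W,y)\mapsto t^{-1}T_ty(t)$ is smooth on spaces of continuous curves. The integral form of the equation is thus a smooth family of invertible linear maps. Its inverses are locally uniformly bounded in each norm, so they form a continuous family. A continuous family of inverses of a smooth family is smooth \cite[Theorem I.5.3.1]{Ha}. This proves the claim.

\emph{Step 2: uniqueness.} Let $W$ and $W+U$ be solutions, and put
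\[
y(t)=\frac1t\int_0^t\Ad(g_s^{-1})U(s)\,ds,\qquad y(0)=U(0).
\]
Apply Taylor's formula to $V\circ\ev$ at $tW(t\,\cdot)$, in the direction $tU(t\,\cdot)$. By \eqref{eq:var} and \eqref{eq:ode},
\[
tU(t)=t\,dV_{g_t}\Ad(g_t)y(t)+O(t^2\|U\|_k^2).
\]
It follows that $\dot y=t^{-1}T_ty+O(\|U\|_k^2)$, and hence
\begin{equation}\label{eq:diff}
U=\mathcal L_W^i\big(y(i)\big)+O(\|U\|_k^2),\qquad i=0,1 .
\end{equation}
We also have
\begin{equation}\label{eq:end}
\ev(W+U)\ev(W)^{-1}-\id=\Ad(g_1)y(1)+O(\|U\|_k^2).
\end{equation}
By continuity of the second derivatives, these estimates hold in $\|\cdot\|_0$, for a fixed $k$, on a neighbourhood of zero. They hold in every norm, with a suitable $k$, when $W$ and $U$ range over compact sets.

By interpolation, $\|U\|_k^2\le C\|U\|_0^{3/2}\|U\|_{4k}^{1/2}$. On a small ball $\mathcal O$ for $\|\cdot\|_{4k}$, this term can be absorbed in the left side of \eqref{eq:diff}. So any two solutions in $\mathcal O$ satisfy
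\begin{equation}\label{eq:lip}
\|U\|_0\le C\|U(0)\|_0,\qquad \|U\|_0\le C\dist\big(\ev(W+U),\ev(W)\big).
\end{equation}

Apply Theorem \ref{thm:exist} to the ball $\mathcal O$. For $X\in\Omega$, let $S(X)$ be the unique solution in $\mathcal O$ with initial value $X$, and put $E=\ev\circ S$. By \eqref{eq:lip}, $E$ is injective. Applying (B) with a larger $k$ and a smaller $\epsilon$, we get a map $\psi:\Omega_*\to\Omega$ with
\[
E\circ\psi=\ev .
\]

\emph{Step 3: smoothness.} Let $X(p)$ be a smooth curve in $\Omega$, and put $W_p=S(X(p))$. This curve is Lipschitz for $\|\cdot\|_0$ by \eqref{eq:lip}, and it is locally bounded in every norm. By interpolation it is H\"older with exponent $2/3$ in every norm. So the error in \eqref{eq:diff} is $O(|p'-p|^{4/3})$, and $W_p$ is differentiable with
\[
\partial_pW_p=\mathcal L^0_{W_p}\big(X'(p)\big).
\]
By Step 1 and induction, $W_p$ is smooth. Hence $S$ is smooth. Also $S(0)=0$ and $dE_0=\id$.

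Now take a smooth curve in $\Omega_*$. Let $g(p)$ be its image under $\ev$, let $Z(p)\in\fh$ be the velocity of $g(p)$, and let $W_p$ be the solution ending at $g(p)$. The same argument, using \eqref{eq:end}, gives
\[
\partial_pW_p=\mathcal L^1_{W_p}\big(\Ad(g(p)^{-1})Z(p)\big).
\]
Hence $\psi$ is smooth.

\emph{Step 4: the group structure.} Transport the manifold structure of $\Omega$ to $E(\Omega)$. In this chart, near zero, the group operations are given by applying $\psi$:
\begin{itemize}
\item to the concatenation of $S(X')$ and $S(X)$, for multiplication;
\item to the reversal of $S(X)$, for inversion;
\item to $\Ad(h)S(X)$, for conjugation by $h\in G$.
\end{itemize}
All three are smooth. A group with a chart at $e$ in which these operations are smooth near $e$ has a unique compatible Lie group structure \cite[Theorem II.2.1]{Ne}. Property (1) follows from $dE_0=\id$.

Let $f$ be a map as in (2), and work in a convex chart around a point $x_0$. Let $W_x$ be the velocity of $t\mapsto f(x_0+t(x-x_0))$. Then $x\mapsto W_x$ is smooth, and near $x_0$
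\[
f(x)=E\big(\psi(W_x)\big)f(x_0).
\]
This proves (2). Properties (1) and (2) imply uniqueness. Applied to the flows of smooth curves in $\fh$ and to $\ev$, property (2) gives connectedness and regularity.

For the converse, the exponential map of a regular Lie subgroup is given by flows, and its adjoint action is the push-forward. \qed

\subsection{Proof of Theorem \ref{thm:closed} and Corollary \ref{cor:poisson}}

Let $c$ be a smooth curve in $H$ with $c(0)=e$. By Lemma \ref{lem:prod}, the elements $c(t/m)^m$ are bounded in every norm. They converge to $\exp(t\dot c(0))$ in $C^0$, hence in $C^\infty$. So
\[
\fh=\{X:\exp(tX)\in H\text{ for all }t\}
\]
is exactly the set of velocities of smooth curves in $H$. This description shows that $\fh$ is a linear space, and the definition shows that it is closed and invariant under $\Ad(H)$.

Theorem \ref{thm:alg} applies to $\fh$, and $G\subset H$ because $H$ is closed. The formula for conjugation in Step 4 is valid for all $h\in H$. So $H$ is a Lie group with identity component $G$. The characterization of smooth maps follows from property (2), and it implies uniqueness.

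The corollary is the case $H=\{g:g_*\Pi=\Pi\}$. \qed

\section{Appendix 1: Proof of Theorem \ref{thm:exist}}

We treat (A) and (B) together. For $W\in\cR$, let $g_t$ be the curve with velocity $W$, normalized by $g_0=e$ in case (A) and by $g_1=\ev(W_*)$ in case (B). In both cases $g_t=\ev(W^{[t]})$, where $W^{[t]}$ is obtained by restriction, reversal and concatenation. It depends affinely on $W$, and its values are values of $W$ or $W_*$ multiplied by scalars in $[-2,2]$.

Increase $k$ so that $k\ge k_1$ and so that, on a small ball for $\|\cdot\|_k$, we have:
\begin{itemize}
\item Proposition \ref{prop:V}(b) for $j\le100$, (c) for $N=300$, and (d);
\item the bound $\|d^2(V\circ\ev)(U,U)\|_0\le C\|U\|_k^2$.
\end{itemize}
Choose $k_0$ much larger than $k$, and then $n_0\ge k_0$ large. The neighbourhoods $\Omega$ and $\Omega_*$ are the balls of radius $\delta_{n_0}^3$ for $\|\cdot\|_{k_0}$. Put $t_n=\delta_n^\eta$.

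For $n\ge n_0$ we construct $W^n\in\cR$, with associated curve $g^n_t$, a number $P_n\ge1$ and a sequence $B^n$. Put $D^n_j=C_j\delta_n^{-a}B^n_j$, where $C_j$ and $a$ dominate all the losses in the step below. Let $\mathcal S_n$ be the set of points of $\cU_0$ within $\frac12\delta_n^{7/4}$ of the curve $g^n$. We require:
\begin{itemize}
\item[$(1_n)$] $W^n$ is constant on $[0,t_n)$, $|g_0^n|\le\delta_n^2$, and $\|V(g^n_t)-tW^n(t)\|_0\le\delta_n^2$ for $t\ge t_n$;
\item[$(2_n)$] $\|W^n-W^{n-1}\|_k\le\delta_{n-1}^{1.8}$ if $n>n_0$;
\item[$(3_n)$] $W^n$ and $W_*$ take values in $P_n\cK(B^n)$, with $P_n\le\delta_n^{-a}$;
\item[$(4_n)$] $B^n$ bounds the references of level $<n$ active on $\mathcal S_n$, and $D^n_{k_0}<R_n$.
\end{itemize}
By $(2_n)$, all the $W^n$ stay in the small ball chosen above.

We start with $W^{n_0}=X$ in case (A) and $W^{n_0}=0$ in case (B). Take $P_{n_0}=1$, and let $B^{n_0}_j$ be $1$ plus $C_j$ times the $C^j$-norm of the data. Then $(3_{n_0})$ holds, because every vector of $\fh$ is the initial velocity of its flow. All references of level $<n_0$ active on $\mathcal S_{n_0}$ are constant. The other conditions are immediate.

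Assume $(1_n)$--$(4_n)$. Write $\delta=\delta_n$, $\tau=t_{n+1}$, $W=W^n$ and $g_t=g^n_t$.

\emph{Step 1: replacing $g_t$ by a word.} By $(4_n)$ and interpolation, every generator of $\cK(D^n)$ satisfies
\begin{equation}\label{eq:low}
\|c\|_3\le\delta^{-1}.
\end{equation}
Apply Lemma \ref{lem:trotter} to $W^{[t]}$. We get a path $\tilde c_t$ that is $\delta^{a_0}$-close in $C^0$ to $s\mapsto\ev(sW^{[t]})$ and satisfies
\[
\|\tilde c_t\|_j\le C_j\delta^{-a}B^n_j\qquad\text{for all }j .
\]
Both paths have $C^{k_0-1}$-norm at most $\delta^{-a-r}$. By interpolation, their $C^{k_1}$-distance is at most $\delta^5$. So $\tilde c_t$ is admissible of level $0$. Let $\tilde g_t$ be its endpoint.

\emph{Step 2: the Newton correction.} Put $\rho_t=V(g_t)-tW(t)$. For $t<t_n$ we have $g_t=\exp(tW(0))g_0$. So Proposition \ref{prop:V}(c) and $(1_n)$ give $\|\rho_t\|_0\le C\delta^2$ for all $t$. Since $\|\rho_t\|_{100}\le C$, we get $\|\rho_t\|_1\le C\delta^{1.98}$.

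Define $T_t$ by \eqref{eq:T}, and put $f_t=\Ad(g_t^{-1})\rho_t$. On $[\tau,1]$ we have $|g_t|\le Ct$, so we can solve
\begin{equation}\label{eq:newton}
\dot y=t^{-1}T_ty+t^{-2}f_t ,
\end{equation}
with $y(\tau)=0$ in case (A) and $y(1)=0$ in case (B). Put
\[
U(t)=\Ad(g_t)\tfrac{d}{dt}(ty)=\Ad(g_t)\big(y+T_ty+t^{-1}f_t\big).
\]
By \eqref{eq:var}, adding $U$ to $W$ cancels $\rho$ to first order on $[\tau,1]$. Moreover,
\[
\|y\|_1+\|U\|_1\le C\tau^{-1}\delta^{1.98}\le C\delta^{1.96}.
\]

\emph{Step 3: replacing the correction.} Apply Proposition \ref{prop:V}(d) to $g_t$, $\tilde c_t$ and $Z=\Ad(g_t)(ty)$. Then replace $\Ad(g_t^{\pm1})$ by $\Ad(\tilde g_t^{\pm1})$, which costs $O(\delta^4)$ on vectors of bounded $C^1$-norm. We obtain
\begin{equation}\label{eq:split}
T_t(ty)+f_t=\tilde T_t(ty)+\kappa_t+O(\delta^{2.86}),
\end{equation}
where $\tilde T_t=\Ad(\tilde g_t^{-1})\tilde\cB_t\Ad(\tilde g_t)$ has mass at most $Ct^{\eta/3}$, and
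\[
\kappa_t\in(\delta^{-a}+P_n)\,\Ad(\tilde g_t^{-1})\cK(B'),\qquad B'_j=C_j\delta^{-a}B^n_j .
\]
The left side of \eqref{eq:split}, as well as $y$ and $g_t$, are uniform limits of step functions. So we may take $\tilde g_t$, $\tilde T_t$ and $\kappa_t$ piecewise constant in $t$, without changing the estimates. Note that \eqref{eq:split} gives $\|\kappa_t\|_0\le1$.

Consider the Picard series for $\dot{\tilde y}=t^{-1}\tilde T_t\tilde y+t^{-2}\kappa_t$, with the same boundary condition as $y$. Its term containing $m$ factors $\tilde T$ has $C^0$-norm at most $\tau^{-1}C^{m+1}/m!$. Let $\tilde y$ be the sum of the terms with
\[
m\le m_n=\frac{\log(1/\delta)}{\sqrt{\log\log(1/\delta)}} .
\]
The omitted terms add up to $O(\delta^4)$. On $[\tau,1]$ put
\[
\tilde U(t)=\Ad(\tilde g_t)\big(\tilde y+\tilde T_t\tilde y+t^{-1}\kappa_t\big).
\]
Comparing with \eqref{eq:newton} by means of \eqref{eq:split}, we get
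\begin{equation}\label{eq:UU}
\|\tilde U-U\|_0\le\delta^{2.8},\qquad \|\tilde U\|_0\le\delta^{1.9}.
\end{equation}

Each $\tilde U(t)$ is an integral of vectors $\Ad(h)\kappa$ with $\kappa\in(\delta^{-a}+P_n)\cK(B')$, against a measure of mass at most $C/\tau$. Here $h$ is a product of $O(m_n)$ elements of $G$, each small in $C^1$ and of $C^j$-norm at most $B'_j$.

Let $c$ be a generator of $\cK(B')$. By \eqref{eq:low}, the path $s\mapsto c(\delta^2s)$ is small in $C^1$. By Lemma \ref{lem:prod}, the path $s\mapsto h\,c(\delta^2s)\,h^{-1}$ has $C^j$-norm at most $C_je^{C_jm_n}B'_j$. Since $m_n=o(\log(1/\delta))$, this is at most $C_j'\delta^{-1}B'_j\le D^n_j$. The initial velocity of this path is $\delta^2\Ad(h)\dot c(0)$. Therefore
\begin{equation}\label{eq:hull}
\tilde U(t)\in\delta^{-a}P_n\,\cK(D^n).
\end{equation}
The exponent in the scalar factor of \eqref{eq:hull} does not depend on the bound for $P_n$.

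\emph{Step 4: the new approximation.} Extend $\tilde U$ to $[0,\tau)$ by $0$ in case (A) and by $\tilde U(\tau)$ in case (B). Put
\[
W^{n+1}=W+\tilde U,\qquad P_{n+1}=(1+\delta^{-a})P_n .
\]
Let $B_j^{n+1}$ be the maximum of $D^n_j$ and of the $C^j$-norms of the references of level $n$ active on $\mathcal S_n$. Then $(3_{n+1})$ follows from \eqref{eq:hull} and $\prod_{m\le n}\delta_m^{-1}\le\delta_{n+1}^{-4}$.

We have $\|\tilde U\|_{k_0-1}\le P_{n+1}R_n$. With \eqref{eq:UU} and interpolation this gives $(2_{n+1})$. In particular $\mathcal S_{n+1}\subset\mathcal S_n$.

Every point of $\mathcal S_n$ is within $\delta^{7/4}$ of some $\tilde g_t$. So Lemma \ref{lem:branch}(2) gives
\begin{equation}\label{eq:rec}
B_j^{n+1}\le R_n+D^n_j\qquad\text{whenever } j\le n,\text{ and } j=1\text{ or }D^n_{j-1}<R_n .
\end{equation}
For $j=k_0$, this and \eqref{eq:catch} give $(4_{n+1})$.

By Taylor's formula, the new residual on $[\tau,1]$ is at most
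\[
C\|\tilde U-U\|_0+C\|\tilde U\|_k^2\le\delta^{2.7}.
\]
In case (A) we have $g_0^{n+1}=e$. In case (B) we have $g_0^{n+1}=\exp(-\tau W^{n+1}(\tau))\,g_\tau^{n+1}$, and Proposition \ref{prop:V}(c) gives
\[
|g^{n+1}_0|\le C(\delta^{2.7}+\tau^{300}).
\]
Since $\delta_{n+1}^2=\delta^{2.5}$, this proves $(1_{n+1})$.

\emph{Convergence.} By \eqref{eq:rec} and \eqref{eq:catch}, for every $j$ there is $n_j$ such that $D^n_j<R_n$ for $n\ge n_j$. There are finitely many references of each level. So $n_j$, and the numbers $B^n_j$ with $n\le n_j$, are bounded in terms of the $C^j$-norm of the data. For $n\ge n_j$ we have
\[
\|W^{n+1}-W^n\|_0\le\delta_n^{1.9},\qquad \|W^{n+1}-W^n\|_{j-1}\le\delta_n^{-a-r},
\]
with exponents independent of $j$. By interpolation, $W^n$ converges in every norm, with bounds that are uniform on bounded sets of data.

By $(1_n)$, the limit $W$ has $g_0=e$, satisfies \eqref{eq:ode}, and is continuous at $0$. By \eqref{eq:ode} it is continuous on $(0,1]$. In case (A), $W(0)=X$. Finally, $(2_n)$ gives $\|W\|_k<\epsilon$ if $n_0$ is large. \qed

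\section{Appendix 2: Some technical results}

We write $\pr$ for the nearest point retraction onto $M$.

\subsection{Products of diffeomorphisms}

\begin{lem}\label{lem:prod}
There is $\epsilon_0>0$ with the following property. Let $g_1,\dots,g_m$ be diffeomorphisms, or smooth families of diffeomorphisms, with $\|g_i\|_1\le\epsilon_0$. Put $s_k=\sum_i\|g_i\|_k$ and $g=g_1^{e_1}\cdots g_m^{e_m}$, with $e_i=\pm1$. Then
\[
\|g\|_k\le C_ke^{C_ks_1}s_k\qquad(k\ge1).
\]
If $j\in\{0,1\}$ and $s_{j+1}\le1$, then
\[
\Big\|g-\id-\sum_ie_i(g_i-\id)\Big\|_j\le Cs_{j+1}^2 .
\]
If $\|W\|_1\le1$, the curve $s\mapsto\ev(sW)$ has $C^k$-norm at most $C_k\|W\|_k$.
\end{lem}

\begin{proof}
We regard a family as a diffeomorphism of the product of $M$ with the parameter space. Let $\id+v_t$ be the inverse of the flow of a vector field $W$. Then $\partial_tv+W\cdot\nabla v=-W$. Differentiating $k$ times and interpolating gives
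\[
\tfrac{d}{dt}\|v\|_k\le C_k\big(\|W\|_1\|v\|_k+\|W\|_k(1+\|v\|_1)\big).
\]
Apply Gronwall's lemma, first for $k=1$ and then in general. This bounds the flow and its inverse in $C^k$ by $C_k\exp\big(C_k\int\|W\|_1\big)\int\|W\|_k$, which proves the last assertion.

Each $g_i$ is the endpoint of the curve $s\mapsto\pr(\id+s(g_i-\id))$. By the tame estimates for composition and inversion \cite[II.2]{Ha}, the velocity of this curve has $C^k$-norm at most $C_k\|g_i\|_k$. Concatenating these velocities proves the first assertion. The second follows by telescoping from
\[
\|(g_i-\id)\circ h-(g_i-\id)\|_j\le C\|g_i\|_{j+1}\|h\|_j,
\]
which holds for $h$ bounded in $C^1$.
\end{proof}

\begin{lem}\label{lem:straight}
Let $c$ be a path with $m\|c\|_2\le\epsilon_0$. There is a path $c'$ with the same endpoint such that
\[
\|c'\|_k\le C_km\|c\|_k\quad(k\ge1),\qquad \|c'\|_0\le|c(1)|+C\big(\|c\|_2/m+\|c\|_2^2\big).
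\]
\end{lem}

\begin{proof}
Put $f_i(s)=c((i+s)/m)\,c(i/m)^{-1}$ and $c'=f_{m-1}\cdots f_0$. At $s=1$ the product telescopes to $c(1)$. The first bound follows from Lemma \ref{lem:prod}. For fixed $s$ we have $\|f_i(s)\|_1\le C\|c\|_2/m$ and
\[
f_i(s)-\id=\tfrac sm\,\dot c(i/m)+O\big(\|c\|_2/m^2+\|c\|_2^2/m\big).
\]
So $c'(s)-\id=sv+O(\|c\|_2/m+\|c\|_2^2)$, with $v$ independent of $s$. Comparing with $s=1$ gives the second bound.
\end{proof}

The next lemma plays the role of the smoothing operators. The vectors in $\cK(B)$ are one derivative rougher than its generators, and the lemma recovers this derivative at a polynomial cost.

\begin{lem}\label{lem:trotter}
Let $P\ge1$ bound the $C^3$-norms of the generators of $\cK(B)$. Let $W\in\cR$ take values in $P\cK(B)$, with $\|W\|_1\le1$. For every small $\epsilon>0$ there is a path $\tilde c$ such that
\[
\sup_s\dist\big(\tilde c(s),\ev(sW)\big)\le\epsilon,\qquad
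\|\tilde c\|_k\le C_k(P/\epsilon)^aB_k\quad(k\ge1).
\]
\end{lem}

\begin{proof}
Cut $[0,1]$ into $m=\lceil P^4/\epsilon\rceil$ equal intervals. Let $X_j\in P\cK(B)$ be the mean of $W$ on the $j$-th one. Approximate $X_j$ by a finite combination $P\sum_i\lambda_i\dot c_i(0)$, where the $c_i$ are generators and $\sum|\lambda_i|\le1$.

By Carath\'eodory's theorem, we can reduce this combination to at most $(P/\epsilon)^a$ terms without changing its $1$-jets on a net of mesh $\epsilon/P^2$. All these vector fields have $C^2$-norm at most $CP^2$. So the reduced combination is $C\epsilon$-close to $X_j$ in $C^1$. Put
\[
b_j(s)=\prod_ic_i\big(|\lambda_i|Ps/m\big)^{\operatorname{sign}\lambda_i}.
\]
The $C^2$-norms of the factors add up to at most $CP^2/m$. By Lemma \ref{lem:prod}, $\|b_j\|_k\le C_k(P/\epsilon)^aB_k$. In the $C^1$-norm on $[0,1]\times M$, the same lemma gives
\[
b_j(s)=\id+sX_j/m+O\big(\epsilon/m+P^4/m^2\big).
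\]
In particular $\sum_j\|b_j\|_1\le C$. So Lemma \ref{lem:prod} gives the required bound for $\tilde c=b_m\cdots b_1$.

The flow of $sW$ over the $j$-th interval is $\id+sX_j/m+O(m^{-2})$ in $C^0$. Telescoping gives $\dist(\tilde c(s),\ev(sW))\le C\epsilon$. It remains to replace $\epsilon$ by $\epsilon/C$.
\end{proof}

\subsection{Logarithms}

A smooth family $u_s$ of diffeomorphisms with $u_0=e$ acts on $C^\infty(M)[[s]]$ by an algebra automorphism congruent to $1$ modulo $s$. Its logarithm is a derivation. Thus it is a formal vector field $\log u_s$, whose exponential is the Taylor series of $u_s$.

\begin{lem}\label{lem:formal}
Let $u_s,v_s$ be such families. Let $c_s$ be a smooth family of curves starting at $e$, with $c_0$ constant. Modulo $s^{N+1}$, we have
\[
\Lambda_N(u_s)\equiv\log u_s,\qquad J^N(c_s)\equiv\log c_s(1).
\]
Moreover, there are words $w_i$ in the commutator subgroup and polynomials $p_i$ with $p_i(0)=0$, depending only on $N$, such that \eqref{eq:bch} holds modulo $s^{N+1}$ for all $\ell\ge1$.
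\end{lem}

\begin{proof}
The first identity is the series of the logarithm, applied to the inclusion $M\to\R^q$. The formula for the derivative of the exponential gives $\partial_t\log c=\chi(\Ad c)\xi$, where
\[
\chi(z)=\frac{\log z}{z-1}=\sum_{j\ge0}\frac{(1-z)^j}{j+1}.
\]
Integrating in $t$ gives the second identity.

For the last assertion, work in the free nilpotent Lie algebra $\mathfrak n$ of step $N$ generated by $\log x$ and $\log y$. By the Baker--Campbell--Hausdorff formula,
\[
\log(yx)=\log x+\log y+\sum_{j\ge1}F_j ,
\]
where $F_j\in[\mathfrak n,\mathfrak n]$ is homogeneous of degree $j$ in $\log x$. The logarithm of an iterated group commutator is the corresponding iterated bracket, plus longer brackets. So finitely many such logarithms span $[\mathfrak n,\mathfrak n]$, and we can write $F_j=\sum_ib_{ji}\log w_i(x,y)$. Replacing $x$ by $x^\ell$ multiplies $F_j$ by $\ell^j$. We take $p_i(z)=\sum_jb_{ji}z^j$.
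\end{proof}

\begin{lem}\label{lem:defect}
Let $j\le N_n$. Let $h$ be a diffeomorphism and $c$ a curve starting at $e$, both of $C^{k+j+2}$-norm at most $\delta_n^{3/4}$. Then the three expressions
\[
J_n(c)-L_n(c(1)),\qquad L_n(h)-\Lambda_j(h),\qquad \Delta_Q(h)\ \text{ with }c\text{ in place of }c_Q
\]
have $C^k$-norm at most $C_{k,j}\,\delta_n^{j/2-1}$.
\end{lem}

\begin{proof}
Put $h_s=\pr(\id+s(h-\id))$ for $|s|\le\delta_n^{-1/2}$, and define $c_s$ in the same way. In the variable $s'=\delta_n^{1/2}s\in[-1,1]$, these families have $C^{k+j+2}$-norm $O(\delta_n^{1/4})$.

Each of the three expressions involves words of length at most $\delta_n^{-1/4}$, with coefficients of total size at most $\delta_n^{-1}$. By Lemma \ref{lem:prod}, each is $O(\delta_n^{-1})$ in $C^{k+j}([-1,1]\times M)$. By Lemma \ref{lem:formal}, each is $O(s'^{\,j+1})$ at $s'=0$. Taylor's formula of order $j$ at $s'=\delta_n^{1/2}$ gives the result.
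\end{proof}

\end{document}
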